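# A note on crystalline torsion and semi-stability

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove the $l=p$ counterpart of Raynaud's criterion for semi-stable reduction, in all Hodge–Tate weights. A lattice $T$ in a de Rham representation with weights in $[0,h]$ is semi-stable as soon as $T/p^nT$ is torsion crystalline with weights in $[0,h]$ for a single $n\ge c\,h\log_p(pe)$. Here $e$ is the absolute ramification index of the base field and $c$ is an absolute constant. The level depends neither on the rank of $T$ nor on a field over which $T$ becomes semi-stable, and it is optimal up to the value of $c$.

**Une note sur la torsion cristalline et la semi-stabilité**

**Résumé**

Nous démontrons l'analogue, pour $l=p$ et en tous poids, du critère de Raynaud. Un réseau $T$ d'une représentation de de Rham à poids dans $[0,h]$ est semi-stable dès que $T/p^nT$ est cristallin de torsion à poids dans $[0,h]$ pour un seul $n\ge c\,h\log_p(pe)$. La constante $c$ est absolue, et la borne est optimale à cette constante près.

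**Notation:**

$K$: a complete discretely valued field of characteristic $0$, with perfect residue field $k$ of characteristic $p\geq 2$.

$e$: the absolute ramification index of $K$. We put $\lambda=\log_p(pe)$.

$G$: the absolute Galois group of $K$.

$\chi$: the cyclotomic character, which has Hodge–Tate weight $1$.

$h$: an integer $\ge1$.

$v$: the valuation with $v(p)=1$. For a matrix we take the minimum over the entries, and for an operator $L$ we take $\inf_x\,(v(Lx)-v(x))$.

$O(x)$: a real number bounded by an absolute constant times $x$.

## 1. Torsion crystalline representations

For $l\ne p$, semi-stability is visible at a fixed finite level. Raynaud's criterion [SGA7, IX 4.7] says that an abelian variety $A$ over $K$ has semi-stable reduction if $A[l^n]$ is unramified for some $l^n\ge3$. The level does not depend on $A$.

When $l=p$ there are too few unramified modules, and Kim and Marshall [KM] proposed crystalline ones as a substitute. Call a finite $\mathbb Z_p[G]$-module *$h$-crystalline* (resp. *$h$-semi-stable*) if it has the form $\Lambda/\Lambda'$, where $\Lambda'\subset\Lambda$ are stable lattices in a crystalline (resp. semi-stable) representation with weights in $[0,h]$. The generic fiber of a commutative finite flat group scheme of $p$-power order is $1$-crystalline.

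Kim and Marshall computed the $p$-part of the Néron component group from the maximal $1$-crystalline submodules of the $A[p^n]$, and Gunton [Gu] removed their restrictions on $K$ and $p$. Both assume that $A$ is semi-stable. We ask whether the torsion condition detects this assumption, as it does for $l\neq p$.

If all $n$ are used, it does. This is due to Grothendieck [SGA7, IX 5] for abelian varieties and to Liu [L2] in general. The question of a finite level goes back to Katz. Conrad [Con] treated low ramification, Bondarko [Bo] and Liu [L1] treated arbitrary ramification, and Liu [L2] treated higher weights.

In these results the level depends on the ramification of an auxiliary field $L$ over which the object is already known to be semi-stable, and in some of them also on the rank. The reason is that they compare two integral models over $\mathcal O_L$, where full faithfulness holds only up to a power of $p$ that grows with $L$. For abelian varieties, the resulting level grows with the dimension. We show that the base field and the weights suffice.

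**Theorem 1.** *There is an absolute constant $c$ with the following property. Let $T$ be a stable lattice in a de Rham representation $V$ of $G$ with Hodge–Tate weights in $[0,h]$. Suppose that either*

*(a) $T/p^nT$ is $h$-crystalline for some $n\ge c\,h\log_p(pe)$, or*

*(b) $T/p^nT$ is $h$-semi-stable for some $n\ge c\,h^2\log_p(pe)$.*

*Then $V$ is semi-stable.*

The bound in (a) fails with $c=1/4$. We show this at the end of Section 4, where we also deduce the statement for abelian varieties and an effective local constancy of inertial types.

The proof does not use the $p$-adic monodromy theorem. The congruence gives a basis of Berger's module of de Rham periods [Be] in which Frobenius and Galois act almost as they would for a semi-stable representation. A Newton iteration makes this exact. The linear problem at each step has scalar coefficients, so the rank never enters.

Several ideas are borrowed. The linearization of the theorem is Hyodo's equality $H^1_g=H^1_{st}$ [Hy]. Section 2 is the method of Tate [Ta], Sen, and Cherbonnier–Colmez [CC], [Co], with attention to the constants. Using Frobenius to recover a lost radius of convergence is Dwork's trick. Liu [L3] earlier obtained a rank-independent level for the Hodge type of representations already known to be semi-stable.

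## 2. The cyclotomic action on period rings

Completing the maximal unramified extension of $K$ does not affect Theorem 1, so we assume that $k$ is algebraically closed. Put $W=W(k)$ and $F=W[1/p]$, with Frobenius $\sigma$. Let $C$ be the completed algebraic closure of $K$, let $(C^\flat,v^\flat)$ be its tilt, and let $A_{\inf}=W(\mathcal O_{C^\flat})$. With $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$, put
$$q=[\epsilon],\quad X=q-1,\quad t=\log q,\quad \bar X=\epsilon-1,\quad \bar v=v^\flat(\bar X)=\tfrac p{p-1}.$$

For $r>0$ let $v_r(\sum p^i[x_i])=\min_i(i+r\,v^\flat(x_i))$. For a compact interval $J\subset(0,\infty)$, let $B_J$ be the completion of $A_{\inf}[1/p,1/[\bar X]]$ for $v_J=\min_{r\in J}v_r$. We use the following standard facts [Be], [FF].

- Each $v_r$ is multiplicative, so it extends to fractions. We have $v_r(t)=\log_pr+O(1)$.
- Frobenius is an isometric isomorphism $\varphi:B_J\to B_{J/p}$.
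- For $p^{-i}\in J$ there is a map $\iota_i=\iota_0\varphi^{-i}:B_J\to B_{dR}^+$, whose reduction $\theta_i:B_J\to C$ does not lower valuations. These maps give $B_J/t^j\cong\prod_iB_{dR}^+/t^j$.

Let $K_\infty=K(\mu_{p^\infty})$, let $H\subset G$ be its fixer, and put $\tilde B_J=B_J^H$. The field of norms of $K_\infty$ is $k((y))$, separable of degree $e'\le e$ over $k((\bar X))$. Let $\bar\Pi$ be the Eisenstein polynomial of $y$, and put $\delta=v^\flat(\bar\Pi'(y))$.

We first bound $\delta$. The different of an extension $E'/E$ has valuation $\int_{-1}^\infty(1-[E':E'^{\,G_E^w}]^{-1})\,dw$ in the units of $E$ [CG, 2.1]. For $K/F$ this is less than $1+v(e)$, so the upper ramification group $G_F^j$ fixes $K$ for $j=1+2v(e)$. By [Wi, 3.3.6], the ramification group of $k((\bar X))$ of index $p^j-1$ fixes $y$. The same formula then gives $\delta\le\bar vp^j\le2pe^2$.

Let $G_j=\chi^{-1}(1+p^j\mathbb Z_p)$. Choose $m_0=O(\lambda)$ with $m_0\ge v(e)+6$ and $p^{m_0-1}>e(\delta+2)$. Then $\chi(G_{m_0})=1+p^{m_0}\mathbb Z_p$. For $g\in G_j$ we have
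$$v^\flat(\bar\Pi(gy))\ge v^\flat(g\bar X-\bar X)\ge p^j\bar v.$$
For $j=m_0$, this places $gy$ within valuation $>\delta$ of a root of $\bar\Pi$. So the $g\in G_{m_0}$ with $v^\flat(gy-y)>\delta$ form a subgroup of index at most $e$. This subgroup contains $G_m$ for $m=m_0+\lfloor\log_pe\rfloor$, and Taylor's formula gives
$$v^\flat(gy-y)\ge p^m\bar v-\delta\qquad(g\in G_m).\tag{1}$$

Let $K'$ be the fixed field of $G_m$, and choose $\gamma\in G_m$ with $\chi(\gamma)=\exp(p^m)$. Put
$$I_j=[p^{-m-8-j},\,p^{-m-8+j}]\quad(0\le j\le3),\qquad I=I_3.$$
Thus $rp^m\bar v\le1/16$ on $I$. The index $i$ in $\theta_i$ will run over the seven integers with $p^{-i}\in I$.

Finally put
$$\ell=\tfrac{p-1}{pe}\log[\bar X]\in B_{st},\qquad \omega_g=g\ell-\ell,\qquad\omega=\omega_\gamma.$$
Then $B_{st}=B_{cris}[\ell]$, the element $\ell$ is fixed by $H$, and $\varphi\ell=p\ell$. If $v^\flat(x-1)\ge p^{-O(\lambda)}$, the logarithm series gives $v_I(\log[x])\ge-O(\lambda)$. In particular $v_I(\omega_g)\ge-O(\lambda)$ for all $g\in G_F$.

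In this section, $\langle s\rangle$ denotes a quantity of valuation at least $s-O(\lambda)$.

**Lemma 1.** *Let $J\subset I$, and let $M$ be a Banach $B_J$-module with a continuous, isometric, semilinear action of $H$. For $x\in M$ there is $x'\in M^H$ with*
$$v(x'-x)\ge\inf_{g\in H}v(gx-x)-1,$$
*such that $x'-x$ lies in the closed submodule generated by the $gx-x$.*

*Proof.* Let $H'\subset H$ be open and normal. Since $\hat K_\infty^\flat$ is perfect, there is an integral $a\in C^{\flat H'}$ whose trace has valuation in $(0,1]$. Then $\operatorname{Tr}[a]\equiv[\operatorname{Tr}a]\bmod p$ is a unit of $B_J$. So $\alpha=[a]/\operatorname{Tr}[a]$ has trace $1$ and $v_J(\alpha)\ge-1$.

Replace $x$ by $\sum_{g\in H/H'}g(\alpha)g(x)$. This changes $x$ by an amount allowed in the statement. For $H'$ small enough, it raises $\inf_g v(gx-x)$ by at least $1$. Iterate. ∎

In particular, an invariant class in a quotient of $M$ has an invariant lift, with a loss of $O(1)$ in valuation. Averaging also shows that the finite sums $\sum p^i[x_i]$ with $x_i\in\hat K_\infty^\flat$ are dense in $\tilde B_J$. We need two further facts.

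*Gluing.* If two intervals meet in a point $r$, then sections that agree at $r$ glue. Moreover, every $x\in\tilde B_{\{r\}}$ is a sum of sections over the two intervals, each of valuation at least $v_r(x)$. To see this, separate the terms $p^i[x_i]$ according to the sign of $v^\flat(x_i)$.

*Interpolation.* Given $x_i\in\hat K_\infty$, there is $x\in\tilde B_I$ with $\theta_ix=x_i$ and $v_I(x)\ge\min_iv(x_i)-O(1)$. Indeed, $\theta_i$ maps $A_{\inf}^H$ onto $\mathcal O_{\hat K_\infty}$. The $p^i$-th cyclotomic polynomial in $q$ is killed by $\theta_i$, while its other six values have valuation at most $1$.

Let $\operatorname{tr}:\hat K_\infty\to K'$ be Tate's normalized trace, and put $m'=m+\lfloor\log_p2h\rfloor+1$.

**Lemma 2.** *(i) The operator $\operatorname{tr}$ has valuation $\ge-O(\lambda)$. On its kernel, $\gamma-1$ has an inverse of valuation $>-m$.*

*(ii) Let $-2h\le j_1<j_2\le2h$ and $z\in F$. Suppose that $v(z-1)=m'$, or that $z=1$ and $j_1>0$. Then $\gamma-z$ is bijective on $t^{j_1}\tilde B_I/t^{j_2}\tilde B_I$, with inverse of valuation $\ge-O(h\lambda)$.*

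*(iii) For $j=1$ and $j=2h$, there is $\ell_j\in\tilde B_I$ with $(\gamma-1)\ell_j\equiv\omega\bmod t^j$ and $v_I(\ell_j)\ge-O(j\lambda)$.*

*Proof.* (i) Comparison with the cyclotomic tower over $F$ shows that the different of $K(\mu_{p^j})/K'$ has valuation at least $j-m-1-v(e)$. Hence $v(\operatorname{tr}x)\ge v(x)-3-v(e)$.

By Ax's theorem [Ax], every $x\in\hat K_\infty$ differs from an element of $K'$ by something of valuation at least $v((\gamma-1)x)-2$. So on $\ker\operatorname{tr}$ we have $v(x)\ge v((\gamma-1)x)-5-v(e)$. Surjectivity holds at each finite level, and hence in the completion.

(ii) Put $z_j=z\chi(\gamma)^{-j}$. Then $v(z_j-1)$ equals $m+v(j)$ for $j\neq0$, and equals $m'$ for $j=0$. By (i), $\gamma-z_j$ has an inverse on $\hat K_\infty$ of valuation $\ge-v(z_j-1)-O(\lambda)$.

Solve the equation one power of $t$ at a time, using interpolation and dividing the remainder by $t$. The step $j$ loses $v(z_j-1)+O(\lambda)$. These losses sum to $O(h\lambda)$.

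(iii) The element $\theta_i\omega$ is $\gamma-1$ applied to a multiple of $\log\theta_i[\bar X]$, so its trace is zero. Now (i) and interpolation give $\ell_1$. Then (ii) with $z=1$ gives $\ell_{2h}$. ∎

**Proposition 3.** *(i) Let $x\in\tilde B_{I_1}$ and $\beta\in F$, and put $s=v_{I_1}((\gamma-1)x+\beta\omega)$. Then $\beta=\langle s\rangle$, and $x=x_0+\langle s\rangle$ on $I_0$ for some $x_0\in F$.*

*(ii) Let $z\in\tilde B_I$, and put $s=v_I(z)$ and $s'=\min_iv(\operatorname{tr}\theta_iz)$. Then on $I_2$*
$$z=(\gamma-1)x+\beta\omega+\langle s'\rangle,$$
*where $x\in\tilde B_{I_2}$ and $\beta\in F$ are both $\langle s\rangle$.*

*Proof. Step 1: a ring of Laurent series.* Lift $\bar\Pi$ to a monic polynomial $\Pi$ over $W[[X]]$, with lower coefficients divisible by $X$. Since $r\delta\le1/16$ on $I$, Newton's method gives a root $Y\in\tilde B_I$ with $v_I(Y/[y]-1)\ge3/4$. We have $W[[X]][Y]=W[[Y]]$, and $X$ is $Y^{e'}$ times a unit of this ring.

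For $J\subset I$, let $\mathcal R_J\subset\tilde B_J$ be the closure of $F[Y^{\pm1}]$. Each $v_r$ restricts to a Gauss valuation on it. The element $\Pi'(Y)$ is a unit of $\mathcal R_J$, with $v_r=r\delta$. By (1), for $g\in G_m$,
$$v_r(gY/Y-1)>rp^{m-1}\bar v>r\delta.\tag{2}$$
Thus $gY$ is the unique root of $g\Pi$ with $v_r(gY-Y)>r\delta$. Newton's method finds this root inside $\mathcal R_J$. So $G_m$ acts on $\mathcal R_J$, and $g-1$ raises $v_r$ by more than $rp^{m-1}\bar v$.

*Step 2: a complement.* Let $j$ run over $\mathbb Z[1/p]\cap[0,1)$. We claim that $\tilde B_J=\widehat\bigoplus_jq^j\mathcal R_J$, with projections of valuation $\ge-1$.

The ring $\widehat\bigoplus_j\epsilon^jk[[y]]$ contains $\bar\Pi'(y)\mathcal O_{\hat K_\infty^\flat}$, by trace duality. So every $\bar x\in\hat K_\infty^\flat$ is uniquely $\sum\epsilon^j\bar x_j$ with $\bar x_j\in k((y))$, and
$$v^\flat(\bar x)-\delta-2\le\min_jv^\flat(\bar x_j)\le v^\flat(\bar x).$$
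Lift $\sum c_ay^a$ to $\sum[c_a]Y^a$, and let $x_j$ be the lift of $\bar x_j$. Then
$$v_r\Big(\sum q^jx_j-[\bar x]\Big)\ge r\min_jv^\flat(\bar x_j)+\tfrac12,$$
while $r(\delta+2)\le1/16$.

Apply this to each $p$-adic digit. For arbitrary $x_j\in\mathcal R_J$ tending to zero, it shows that $v_r(\sum q^jx_j)$ is within $1/16$ of $\min_jv_r(x_j)$. By successive approximation it also shows that such sums exhaust $\tilde B_J$. This proves the claim.

Next, $\gamma-1$ has an inverse of valuation $\ge-O(1)$ on the sum of the terms with $j\ne0$. Consider the $j$ with denominator exactly $p^a$. Their terms form a $\gamma$-stable subspace. Put $g=\gamma^{p^{\max(0,a-m)}}$ and $\mu=j(\chi(g)-1)$. Then $\mu\in\mathbb Z_p$, $v(\mu)\le m-1$, and
$$(g-1)(q^jx)=q^j\big((q^\mu-1)x+q^\mu(g-1)x\big).$$
Here $q^\mu-1$ is a unit of $\mathcal R_J$ with $v_r\le rp^{m-1}\bar v$. By (2) the first term dominates. So $g-1$ has a bounded inverse, and so does its factor $\gamma-1$.

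Since $\log(X/[\bar X])=\langle0\rangle$, we may replace $\omega$ by $\log(\gamma X/X)\in\mathcal R_I$ in both statements. We may then assume that $x$ in (i) and $z$ in (ii) lie in $\mathcal R$.

*Step 3: a differential equation.* Put $\mathcal R^+=\mathcal R\oplus F\log X$ and $\nabla=t\,q\,d/dq$. Differentiating $\Pi(Y)=0$ shows that $\nabla=tw\,Y d/dY$, where $w$ is a unit with $v_I(w^{\pm1})\ge-1$.

Choose $M=O(\lambda)$, $M\ge m$, such that $p^Mt$ and $p^M\nabla$ have valuation at least $2$. Put $\gamma_1=\gamma^{p^{M-m}}$. The automorphisms $\gamma_1$ and $\exp(p^M\nabla)$ agree on $q$. They therefore agree on $Y$, by the uniqueness in Step 1, and so on $\mathcal R^+$. Thus
$$(\gamma-1)\Sigma=\gamma_1-1=\Theta\,p^M\nabla,\tag{3}$$
where $\Sigma=\sum_{a<p^{M-m}}\gamma^a$, and $\Theta=\sum_a(p^M\nabla)^a/(a+1)!$ is an isometric automorphism commuting with $\nabla$.

The constant term of $Y\,d\log X/dY$ is $e'$. A series without constant term can be integrated for $Yd/dY$, from $I_j$ to $I_{j-1}$, with a loss of at most
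$$\max_{a\ge1}\big(\log_pa-a/(ep^{m+11})\big)=O(\lambda).$$

For (i), put $\xi=x+\beta\log X$. By (3), $\nabla\xi=\langle s\rangle$, and hence $Yd\xi/dY=\langle s\rangle$. The constant term gives $\beta=\langle s\rangle$. Integration gives the statement about $x$.

For (ii), put $\bar z=p^{m-M}\Sigma z$, so that $z-\bar z=(\gamma-1)\langle s\rangle$. By (3), $\theta_i\bar z$ is fixed by $\gamma$, so it equals $\operatorname{tr}\theta_iz$. Interpolate these values and project to $\mathcal R_I$. This gives $\bar z=\rho+tz_1$ in $\mathcal R_I$, with $\rho=\langle s'\rangle$ and $z_1=\langle s\rangle$.

On $I_2$, integration gives $tz_1=\nabla\xi$ with $\xi=\langle s\rangle$ in $\mathcal R^+$. By (3), $\nabla\xi=(\gamma-1)\Sigma p^{-M}\Theta^{-1}\xi$, which has the required form. ∎

## 3. Almost constant frames

From now on we twist by $\chi^{-h}$, so that all weights lie in $[-h,0]$. For a de Rham lattice $T$ of rank $d$, put
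$$\mathcal E_J(T)=\{x\in T\otimes B_J:\ \iota_ix\in D_{dR}(T)\otimes_KB_{dR}^+\ \text{ whenever }p^{-i}\in J\}.$$
This module contains $t^hT\otimes B_J$ and is stable under $G$. Frobenius maps $\mathcal E_J$ onto $\mathcal E_{J/p}$. The fiber at $\theta_i$ is $D_{dR}(T)\otimes_KC$.

Let $\nu$ be an integer, to be fixed below. A *frame* is a triple $(\mathbf f,\Phi,N)$ of the following kind.

- The row $\mathbf f$ is an $H$-invariant basis of $\mathcal E_I(T)$, and remains a basis on every subinterval.
- The matrices $\Phi,N$ have entries in $F$, with $v(\Phi^{\pm1})\ge-h$ and $v(N)\ge\nu$.

Write $\gamma\mathbf f=\mathbf fU$ and $\varphi\mathbf f=\mathbf fP$. The *precision* of the frame is the least of
$$v_I\big(U-\exp(-N\omega)\big),\qquad v_{I\cap I/p}(P-\Phi),\qquad v\big(N\Phi-p\Phi\,\sigma N\big).$$

**Proposition 4.** *One can choose $\nu=O(h+\lambda)$ so that the following holds. Given a frame $(\mathbf f,\Phi,N)$ of precision $s\ge2\nu$, there is a frame $(\mathbf f(1+Z),\Phi',N')$ of infinite precision, with $Z$, $\Phi'-\Phi$ and $N'-N$ of valuation at least $s-\nu$.*

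*Proof.* Here $\langle s\rangle$ allows a loss of $O(h+\lambda)$, with implied constants independent of $\nu$. We will produce a frame of precision at least $s+\nu-O(h+\lambda)$ by changes of size $\langle s\rangle$. We then choose $\nu$ larger than all these losses by at least $1$, and iterate.

*Step 1: improving $U$.* Write $U=\exp(-N\omega)+Z$.

**Claim:** $\operatorname{tr}\theta_iZ=\langle s+\nu\rangle$.

*Proof.* In the basis $\theta_i(\mathbf f\exp(N\ell_1))$ of the fiber, $\gamma$ has matrix $1+Z'$, where $Z'=\theta_iZ+\langle s+\nu\rangle$. Since $T$ is de Rham, the solutions $x\in\hat K_\infty^d$ of $(1+Z')\gamma x=x$ form a $K'$-space of dimension $d$.

For such $x$ we have $(\gamma-1)x=-Z'\gamma x$. By Lemma 2(i), $x=\operatorname{tr}x+\langle s+v(x)\rangle$. So $\operatorname{tr}$ maps the solution space isometrically onto $K'^d$. Taking traces in the equation gives
$$0=\operatorname{tr}(Z')\operatorname{tr}(x)+\langle2s+v(x)\rangle.$$
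Hence $\operatorname{tr}Z'=\langle2s\rangle$, which proves the claim.

Apply Proposition 3(ii) to each entry of $Z$. On $I_2$ we get
$$Z=(\gamma-1)Z_1+N_1\omega+\langle s+\nu\rangle,\qquad Z_1,N_1=\langle s\rangle.$$
Put $\mathbf f_1=\mathbf f(1-Z_1)$ and $N'=N-N_1$. The matrix of $\gamma$ in $\mathbf f_1$ is
$$U_1=\exp(-N'\omega)+\langle s+\nu\rangle.$$

*Step 2: improving $P$.* On $I_1$, the matrix of $\varphi$ in $\mathbf f_1$ is $P_1=\Phi+R$ with $R=\langle s\rangle$. Also $\Delta=N'\Phi-p\Phi\,\sigma N'$ is $\langle s\rangle$. Expand the commutation relation $U_1\gamma(P_1)=P_1\varphi(U_1)$, using $\varphi\omega=p\omega$. This gives
$$(\gamma-1)R-\Delta\omega=\langle s+\nu\rangle.$$
By Proposition 3(i), $\Delta=\langle s+\nu\rangle$. Moreover $P_1=\Phi'+\langle s+\nu\rangle$ on $I_0$, for a constant matrix $\Phi'=\Phi+\langle s\rangle$. It follows that
$$N'\Phi'-p\Phi'\sigma N'=\langle s+\nu\rangle.\tag{4}$$

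*Step 3: recovering the interval.* Let $J_j=p^{-j}[p^{-m-8},p^{-m-7}]$ for $-2\le j\le3$. These six intervals cover $I$, and $J_0\cap J_1=I_0$. Define bases $\mathbf f^{(j)}$ over $J_j$ by
$$\mathbf f^{(0)}=\mathbf f_1,\qquad \mathbf f^{(j+1)}=\varphi(\mathbf f^{(j)})\Phi'^{-1}.$$
By (4), $\gamma$ has matrix $\exp(-N'\omega)+\langle s+\nu\rangle$ in each of them.

Write $\mathbf f^{(j)}=\mathbf f(1+Z^{(j)})$. Since $P=\Phi+\langle s\rangle$, we have $Z^{(j)}=\langle s\rangle$. By Step 2 and its Frobenius translates, consecutive $Z^{(j)}$ differ by $\langle s+\nu\rangle$ at their common endpoint.

Gluing gives a matrix $Z''$ over $\tilde B_I$ with $Z''=Z^{(j)}+\langle s+\nu\rangle$ on each $J_j$. Then $(\mathbf f(1+Z''),\Phi',N')$ is the required frame. ∎

Fix this $\nu$.

Suppose that $(\mathbf f,\Phi,N)$ has infinite precision. The relation $N\Phi=p\Phi\,\sigma N$ gives $v(N^j)\ge v(N^j)+j-2h$, so $N$ is nilpotent. The relation $\varphi\mathbf f=\mathbf f\Phi$ extends $\mathbf f$ to every interval. The coordinates of $\mathbf f$ then span a finite-dimensional $\varphi$-stable $F$-subspace of $\varprojlim B_J$. Such a subspace lies in $B_{cris}^+$ ([Be, 3.2], [FF, 4.1.3]).

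So $\mathbf e=\mathbf f\exp(N\ell)$ lies in $T\otimes B_{st}$, and it is fixed by $H$ and $\gamma$. Hence **$T$ is semi-stable over $K'$**, and $\mathbf e$ is a basis of $D_{st}$ over $K'$. Define $\tau:G/G_m\to GL_d(F)$ by $g\mathbf e=\mathbf e\,\tau(g)$. Comparing constant terms in $\ell$ gives
$$g\mathbf f=\mathbf f\,\tau(g)\exp(-N\omega_g)\qquad(g\in G).\tag{5}$$

## 4. The $p$-complement to Raynaud's criterion

Put $b=h\lambda$ in case (a) of Theorem 1, and $b=h^2\lambda$ in case (b). Now $\langle s\rangle$ allows a loss of $O(b)$, and $n$ is at least a large absolute multiple of $b$. Valuations on $T\otimes B_I[1/t]$ are computed in a basis of $T$. A *model lattice* is a lattice in a semi-stable representation with weights in $[-h,0]$, required to be crystalline in case (a).

**Lemma 5.** *A model lattice $\Lambda$ has a frame $(\mathbf d,\Phi,N)$ of infinite precision, with $\mathbf d\exp(N\ell)$ a basis of $D_{st}(\Lambda)$. The matrix of $\mathbf d$ in a basis of $\Lambda$, and its inverse, are $\langle0\rangle$. We have $N^{h+1}=0$, and $N=0$ in case (a).*

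*Proof.* Let $\pi$ be a uniformizer of $K$ with Eisenstein polynomial $E$, and put $u=[\pi^\flat]$. We use the following facts about Breuil–Kisin modules ([Ki, 1.2, 1.3, 2.1], [L2, 3.2.2, 5.4.2], [Ga]).

- There is a $G$-stable free $A_{\inf}$-module between $X^h\Lambda\otimes A_{\inf}$ and $\Lambda\otimes A_{\inf}$, with a basis $\mathbf m$ such that $\varphi\mathbf m=\mathbf mP$. Both $P$ and $E^hP^{-1}$ have entries in $W[[u]]$.
- There is a basis $\mathbf e$ of $D_{st}(\Lambda)$ with $\mathbf e\exp(-N\log u)=\mathbf mS$. Here $N$ is the monodromy matrix, up to sign, and $S(u)$ is a matrix of power series converging on the open unit disc, with $S(0)=1$.

The Frobenius matrix of $\mathbf e$ is $\Phi=P(0)$, and $S=P\varphi(S)\Phi^{-1}$. Since $\Phi$ and $p^h\Phi^{-1}$ are integral, $N^{h+1}=0$. Since $v_r(E)\le1$,
$$v_r(S^{\pm1})\ge v_{pr}(S^{\pm1})-h.\tag{6}$$
Iterating the equation for $S$ gives $v_r(S-1)\ge\inf_{j\ge0}(p^jr/e-(j+1)h)$, which is positive for $r\ge2eh$. By (6), $v_I(S^{\pm1})\ge-O(h\lambda+h\log h)$. This suffices in case (b).

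In case (a) we remove the term $h\log h$. Put $R=S^{-1}$, which is holomorphic for $v(u)>1/e$. For each $a\in\mathbb Z_p$ some $g\in G$ sends $u$ to $uq^a$. Since $\mathbf mS$ is invariant, the matrix of this $g$ in $\mathbf m$ is $U_a=S(u)R(uq^a)$, and it has entries in $A_{\inf}$.

Let $\Delta_j$ be the $j$-th finite difference of $a\mapsto U_a$ at $0$. For $i\ge1$, Taylor's formula shows that $\varphi^i(U_a)$ is a polynomial in $a$ of degree less than $j$, modulo $\mathrm{Fil}^jB_{dR}^+$. So $\varphi^i(\Delta_j)\in\mathrm{Fil}^j$ for all $i\ge1$. By [Fo, 5.1.3], $X^j$ divides $\varphi(\Delta_j)$ in $A_{\inf}$. Hence $v_r(\Delta_j)\ge j$ at $r=p$.

Differentiating the Mahler expansion at $a=0$ gives
$$t\,S\,u\frac{dR}{du}=\sum_{j\ge1}(-1)^{j-1}\frac{\Delta_j}j.$$
So $S\,u\,dR/du=\sum_{j\ge1}Q_ju^j$ with $v(Q_j)\ge-O(1)-jp/e$. The coefficients of $R$ satisfy $jR_j=\sum_{i\ge1}R_{j-i}Q_i$, so $v(R_j)\ge-j\,O(p)$. Thus $v_r(R-1)>0$ once $r$ exceeds an absolute multiple of $pe$. Now (6) gives $v_I(S^{\pm1})\ge-O(h\lambda)$. In case (a) we take $\mathbf d=\mathbf mS$.

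In case (b) it remains to adjust for $N$. The group $G$ acts on $\mathbf mS$ through the matrices $\exp(atN)$, $a\in\mathbb Z_p$, so these are $\langle0\rangle$. Interpolation at $a=0,\dots,h$ shows that every $N^j$ is $\langle0\rangle$.

Next, $\log u-\ell=\frac1e\log[x]$ with $x=(\pi^\flat)^e/\bar X^{(p-1)/p}$. The untilt of $\bar X^{1/p^2}$ is congruent to $\zeta_{p^2}-1$ modulo $p$. So the untilt of $x$ is congruent modulo $p^{1/2}$ to a unit of $K(\zeta_{p^2})$. Up to a factor in $k^\times$, we therefore have $v^\flat(x-1)\ge1/(p^2e)$. Hence $v_I(\log u-\ell)\ge-O(\lambda)$. It follows that
$$\mathbf d=\mathbf e\exp(-N\ell)=\mathbf mS\exp(N(\log u-\ell))$$
has matrix and inverse matrix $\langle0\rangle$. By the semi-stable comparison, it is a basis of $\mathcal E_J(\Lambda)$ for every $J$.

Finally, replace the lattice $W^d$ spanned by $\mathbf e$ with $\sum_{j\le h}p^{-\nu j}N^jW^d$. In a basis of this lattice, $v(N)\ge\nu$ and $v(\Phi^{\pm1})\ge-h$. The change of basis costs $O(b)+h\nu=O(b)$. ∎

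The next lemma shows that vectors which are almost periods lie near actual periods.

**Lemma 6.** *Let $T$ be a de Rham lattice with weights in $[-h,0]$. Suppose there is a split injection $\alpha':T\to\Lambda'$ into a model lattice, commuting with $G$ modulo $p^n$. Let $\mathbf x=\langle0\rangle$ be a finite row in $T\otimes B_I$ with*
$$g\mathbf x=\mathbf x\exp(-N\omega_g)+\langle n\rangle\qquad(g\in G),$$
*where $N$ is a matrix over $F$ with $v(N)\ge\nu$ and $N^{h+1}=0$, and $N=0$ in case (a). Then $\mathbf x=\mathbf f+\langle n\rangle$ for a row $\mathbf f$ in $\mathcal E_I(T)^H$.*

*Proof.* Give quotient valuations to
$$\mathcal W=T\otimes B_I/t^h,\qquad \mathcal W'=\Lambda'\otimes B_I/t^h,\qquad\mathcal Q=(T\otimes B_I)/\mathcal E_I(T).$$
These modules, and $t^{-h}\mathcal E_I(\Lambda')/(\Lambda'\otimes B_I)$, are successive extensions of modules $C(j)$ with $|j|\le h$. For $\mathcal Q$, only $j<0$ occurs. By Lemma 1, their $H$-invariants are successive extensions of the $\hat K_\infty(j)$. So $\gamma-z$ is bijective on these invariants whenever $z\in F$ and $v(z-1)=m'$.

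**Claim:** for these $z$, the operator $(\gamma-z)^{-1}$ has valuation $\ge-O(b)$ on $\mathcal Q^H$.

*Proof.* We begin with $\mathcal W'^H$. Let $(\mathbf d',\Phi',N')$ be the frame of $\Lambda'$ from Lemma 5. The basis $\mathbf d'\exp(N'\ell_{2h})$ is fixed by $\gamma$ modulo $t^{2h}$, and its matrix and inverse matrix are $\langle0\rangle$.

Lift a given class to $x'\in(\Lambda'\otimes B_I)^H$ by Lemma 1. Its coordinates in this basis lie in $t^{-h}\tilde B_I$. Lemma 2(ii) gives an $H$-invariant $x\in t^{-h}\mathcal E_I(\Lambda')$ with
$$x=\langle v(x')\rangle,\qquad(\gamma-z)x\equiv x'\bmod t^h\mathcal E_I(\Lambda').$$
The injectivity noted above forces $x\in\Lambda'\otimes B_I$. This proves the bound on $\mathcal W'^H$.

Now let $x\in\mathcal W^H$. The map $\alpha':\mathcal W\to\mathcal W'$ is isometric. By Lemma 1, $\alpha'x$ differs from an element of $\mathcal W'^H$ by $\langle n+v(x)\rangle$. Hence
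$$v(x)\ge\min\big(v((\gamma-z)x),\ n+v(x)\big)-O(b).$$
Since $n$ is large, this is the bound on $\mathcal W^H$. It passes to the quotient $\mathcal Q^H$, which proves the claim.

On $\hat K_\infty(j)$ with $j\ne0$, the operator $(\gamma-1)^{-1}$ has spectral radius $p^{m+v(j)}<p^{m'}$. So on $\mathcal Q^H$ the series
$$(\gamma-z)^{-1}=\sum_{a\ge0}(z-1)^a(\gamma-1)^{-a-1}$$
converges for $v(z-1)=m'$. Since $k$ is infinite, the maximum principle bounds its constant term by its values on this circle. So $(\gamma-1)^{-1}$ has valuation $\ge-O(b)$ on $\mathcal Q^H$.

By Lemma 1 we may assume that $\mathbf x$ is fixed by $H$. Then $\mathbf x\exp(N\ell_{2h})$ is fixed by $\gamma$ modulo $t^h$, up to $\langle n\rangle$. Its image in $\mathcal Q^H$ is therefore $\langle n\rangle$, and so is the image of $\mathbf x$. Subtract from $\mathbf x$ an invariant lift of this image. ∎

*Proof of Theorem 1.* Write $T/p^nT\cong\Lambda/\Lambda'$ with $\Lambda,\Lambda'$ model lattices. Multiplication by $p^n$ is an equivariant map $\kappa:\Lambda\to\Lambda'$, and it embeds $\Lambda/\Lambda'$ in $\Lambda'/p^n\Lambda'$. Lifting the maps modulo $p^n$, we obtain a surjection and a split injection
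$$\Lambda\xrightarrow{\ \alpha\ }T\xrightarrow{\ \alpha'\ }\Lambda'.$$
Both commute with $G$ modulo $p^n$, and $\alpha'\alpha\equiv\kappa\bmod p^n$.

Take frames $(\mathbf d,\Phi,N)$ and $(\mathbf d',\Phi',N')$ as in Lemma 5. Then $\kappa\mathbf d=\mathbf d'\mathcal K$ for a matrix $\mathcal K$ over $F$, with $\mathcal K\Phi=\Phi'\sigma\mathcal K$ and $\mathcal KN=N'\mathcal K$.

The map $\kappa$ has $d=\operatorname{rank}T$ elementary divisors equal to $1$, and the others equal $p^n$. By Lemma 5, those of $\mathcal K$ have the same valuations up to $O(b)$. After changes of basis over $W$, we may assume
$$\mathcal K=\operatorname{diag}(\mathcal K_1,\mathcal K_2),\qquad\mathcal K_1^{\pm1}=\langle0\rangle,\qquad\mathcal K_2=\langle n\rangle,$$
with $\mathcal K_1$ of size $d$. Split $\mathbf d=(\mathbf d_1,\mathbf d_2)$, and split $\mathbf d'$ and the matrices in the same way.

The commutation relations show that the blocks $\Phi_{12}$, $(\Phi^{-1})_{12}$ and $N_{12}$ are $\langle n\rangle$. Therefore
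$$v(\Phi_{11}^{\pm1})\ge-h,\qquad v(N_{11})\ge\nu,\qquad N_{11}\Phi_{11}-p\Phi_{11}\sigma N_{11}=\langle n\rangle.$$
Also $\alpha\mathbf d_2=\langle n\rangle$, because $\alpha'$ is isometric and $\alpha'\alpha\mathbf d_2=\mathbf d_2'\mathcal K_2+\langle n\rangle$.

Apply Lemma 6 to $\alpha\mathbf d$ and keep the first $d$ vectors. We obtain $\mathbf f=\alpha\mathbf d_1+\langle n\rangle$ in $\mathcal E_I(T)^H$, with
$$\varphi\mathbf f=\mathbf f\Phi_{11}+\langle n\rangle,\qquad g\mathbf f=\mathbf f\exp(-N_{11}\omega_g)+\langle n\rangle\quad(g\in G).\tag{7}$$

**Claim:** $\mathbf f$ is a basis of $\mathcal E_J(T)$ for every $J\subset I$, and the coordinates of any $x\in\mathcal E_J(T)$ are $\langle v_J(x)\rangle$.

*Proof.* Write $M^*=M^\vee(-h)$. The transpose of $\alpha$ embeds $T^*$ in the model lattice $\Lambda^*$, so Lemma 6 applies to $T^*$. Apply it to the image, under the transpose of $\alpha'$, of $t^h$ times the dual basis of $\mathbf d'$. Keep the first $d$ vectors, and call the resulting row $\mathbf f^*$.

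The pairing of $\mathcal E_J(T^*)$ with $\mathcal E_J(T)$ takes values in $t^hB_J$. We have
$$t^{-h}(\mathbf f^*,\mathbf f)=\mathcal K_1+\langle n\rangle,$$
which is invertible over $B_I$ with inverse $\langle0\rangle$. So every $x\in\mathcal E_J(T)$ equals $\mathbf f\,(\mathbf f^*,\mathbf f)^{-1}(\mathbf f^*,x)$. This proves the claim.

Thus $(\mathbf f,\Phi_{11},N_{11})$ is a frame of precision $n-O(b)\ge2\nu$. Proposition 4 changes it by $\langle n\rangle$ into a frame of infinite precision. So $V$ is semi-stable over $K'$.

Comparing (5) with (7) gives $\tau(g)=1+\langle n\rangle$ for all $g\in G$. A matrix of finite order congruent to $1$ modulo $p^2$ is the identity. So $\tau$ is trivial, and $V$ is semi-stable over $K$. ∎

We return to an arbitrary perfect residue field and to weights in $[0,h]$, enlarging $c$ if necessary.

**Theorem 2.** *Let $T,T'$ be de Rham lattices with weights in $[0,h]$. Suppose that $T'$ is semi-stable over a finite Galois extension $L/K$ with absolute ramification index $e_L$. Suppose also that $T/p^nT\cong T'/p^nT'$ for some $n\ge c\,h^2\log_p(pe_L)$. Then $T$ is semi-stable over $L$, and $T$ and $T'$ have the same inertial type.*

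*Proof.* Assume $k$ algebraically closed, and run the preceding proof over $L$, with $\Lambda=T'$ and $\Lambda'=p^nT'$. The final frame of $T$ has basis $\alpha\mathbf d+\langle n\rangle$ and monodromy matrix $N+\langle n\rangle$. Moreover $\alpha$ commutes modulo $p^n$ with all of $G_K$.

Formula (5) holds for $g\in G_K$, with the inertial types $\tau,\tau'$ of $T,T'$. It gives $\tau'(g)=\langle0\rangle$ and $\tau(g)=\tau'(g)+\langle n\rangle$. Hence the intertwiner
$$[L:K]^{-1}\sum_{g\in\operatorname{Gal}(L/K)}\tau(g)\tau'(g)^{-1}$$
equals $1+\langle n\rangle$, and is invertible. ∎

**Theorem 3.** *Let $n\ge c\log_p(pe)$. Let $A$ be an abelian variety over $K$ of any dimension. Let $\Gamma$ be the geometric component group of its Néron model, and let $t_A$ be the toric rank.*

*(i) If $A[p^n]$ is $1$-semi-stable, for instance isomorphic to $A'[p^n]$ with $A'$ semi-stable, then $A$ has semi-stable reduction.*

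*(ii) $A[p^n]$ extends to a finite flat group scheme over $\mathcal O_K$ if and only if $A$ is semi-stable and $\Gamma[p^n]\cong(\mathbb Z/p^n)^{t_A}$.*

*In particular, if $A$ has potentially good reduction, then it has good reduction if and only if $A[p^n]$ is finite flat.*

*Proof.* (i) By Theorem 1, $V_pA$ is semi-stable. The passage to $A$ is well known (cf. [CI]), and we recall it. Take a Galois extension over which $A$ is semi-stable. Inertia acts trivially on the Dieudonné module of the semi-abelian special fiber, hence on that fiber itself. It therefore acts unipotently on $V_lA$, and Grothendieck's criterion applies.

(ii) If $A[p^n]$ is finite flat, then $A$ is semi-stable by (i). The formula of Kim–Marshall and Gunton [Gu] gives
$$\Gamma[p^n]\cong\operatorname{Crys}_1(A[p^n])\big/\big(\operatorname{Crys}_1(T_pA)\otimes\mathbb Z/p^n\big),$$
where $\operatorname{Crys}_1$ is the maximal $1$-crystalline submodule. The numerator is all of $A[p^n]$, and $\operatorname{Crys}_1(T_pA)$ is saturated of corank $t_A$. So the quotient is $(\mathbb Z/p^n)^{t_A}$.

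Conversely, under the stated conditions the $p^n$-torsion of the Néron model is quasi-finite, flat and separated, and its two fibers have the same order. Hence it is finite. ∎

**Remark (optimality).** Let $p$ be odd, let $j\ge1$, and take $K=\mathbb Q_p(\zeta_{p^j}+\zeta_{p^j}^{-1})$. Then $\lambda\le2j$ and $\chi(G)=\pm(1+p^j\mathbb Z_p)$. The sign defines a ramified quadratic character $\eta$. On $\chi(G)$ we have
$$\eta(x)\equiv x\sum_{a<\lceil h/2\rceil}\binom{-1/2}{a}(x^2-1)^a\pmod{p^n},\qquad n=j\lceil h/2\rceil.$$
The polynomials of degree at most $h$ that are integral on $\chi(G)$ form a lattice $\Lambda$ in $\bigoplus_{a=0}^h\mathbb Q_p(a)$. The congruence embeds $(\mathbb Z/p^n)(\eta)$ in $\Lambda/p^n\Lambda$.

So $\mathbb Z_p(\eta)$ is de Rham and not semi-stable, yet it is $h$-crystalline modulo $p^n$ with $n\ge h\lambda/4$. Thus (a) is optimal up to its constant. We do not know whether the factor $h^2$ in (b) is needed.

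**Remark (elliptic curves).** Over the same field, let $A$ be the twist by $\eta$ of the canonical lift of an ordinary elliptic curve over $\mathbb F_p$. Since $\eta\equiv\chi\bmod p^j$, the module $A[p^j]$ is a sum of unramified twists of $\mathbb Z/p^j$ and $\mu_{p^j}$. It is therefore finite flat, although $A$ has additive reduction of type $I_0^*$. So the level in Theorem 3 must grow like $\log e$ already in dimension one.

In this example $\Gamma$ has no $p$-torsion, while $\operatorname{Crys}_1(T_pA)=0$ and $R^1\operatorname{Crys}_1(T_pA)$ contains $A[p^j]$. Hence the Kim–Marshall formula $\Gamma(p)\cong R^1\operatorname{Crys}_1(T_pA)_{\rm tor}$ fails without semi-stability, a point left open in [Gu].
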